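# Optimal boundary regularity for nonlocal kinetic equations and conformal welding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the optimal boundary regularity for kinetic equations $\partial_tf+v\cdot\nabla_xf+Lf=F$ with absorbing boundary, where $L$ acts in $v$ with a symmetric kernel $K(h)\asymp|h|^{-n-2s}$. For homogeneous kernels, solutions are $C^{s/(1+s)}$ in the kinetic distance. Unlike the elliptic exponent $s$, this exponent is not universal, and we identify the optimal modulus for every kernel.

The main tool is an exact solution of the half-line problem for all symmetric non-lattice Lévy operators. The role of the Wiener–Hopf factorization is taken by the conformal welding of the primitive of the symbol. We also obtain sharp two-sided persistence estimates for integrated Lévy processes.

## 1. Introduction

We consider operators
$$Lu(v)=\mathrm{p.v.}\int_{\mathbb R^n}\big(u(v)-u(v+h)\big)K(h)\,dh$$
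whose kernels satisfy, for some $s\in(0,1)$ and $0<\lambda\le\Lambda$,
$$\lambda|h|^{-n-2s}\le K(h)=K(-h)\le\Lambda|h|^{-n-2s}.\tag{1.1}$$
The symbol of $L$ is $\psi(\xi)=\int(1-\cos\xi\cdot h)K(h)\,dh$.

The boundary behavior in the Dirichlet problem for $L$ is now well understood. Solutions are $C^s$ for the fractional Laplacian [RS14]. Ros-Oton and Weidner [RW24] discovered that the same exponent holds for all kernels (1.1). Grube and Ros-Oton [GR26] then reached general symmetric operators of order $2s$ by Wiener–Hopf factorization. In each case the decisive step is to solve the problem on a half-line.

Much less is known for the kinetic problem
$$\begin{cases}\partial_tf+v\cdot\nabla_xf+Lf=F&\text{in }(0,2)\times\Omega\times\mathbb R^n,\\ f=0&\text{on }(0,2)\times\Sigma,\end{cases}\tag{1.2}$$
which is the basic linear model for the Boltzmann equation without cutoff in a domain. Here $e(x)$ is the inner unit normal, and
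$$\Sigma=\{(x,v)\in\partial\Omega\times\mathbb R^n:\ v\cdot e(x)\ge0\}$$
is the incoming boundary together with the grazing set.

Interior regularity for such equations was developed in [IS20, IS21], and $L^\infty$ bounds for the Boltzmann equation in domains were proved in [OS24]. For $L=-\Delta_v$ there is a detailed boundary theory [HJV14, Sil22, RW25, KW26], in which the optimal exponent for (1.2) is $1/2$. For nonlocal $L$, the half-line problem had been solved for stable operators [PS15]. To our knowledge it was unsolved for general kernels, and the optimal regularity in domains was unknown even for $(-\Delta_v)^s$.

In this paper we settle both problems. We assume that $\Omega$ is a $C^1$ domain with
$$(y-x)\cdot e(x)>-M_0|y-x|^2\quad\text{for }x\in\partial\Omega,\ y\in\Omega,\qquad\text{where }M_0=0\text{ if }s\le\tfrac12.\tag{1.3}$$
This covers all convex $C^1$ domains and, for $s>\frac12$, all bounded $C^{1,1}$ domains. For $z=(t,x,v)$ and $z'=(t',x',v')$ we use the kinetic distance
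$$d(z,z')=\max\big\{|t-t'|^{\frac1{2s}},\ |x'-x-(t'-t)v|^{\frac1{1+2s}},\ |v-v'|\big\}.$$
We fix $v_*>0$ and set $\mathcal D=[1,2)\times\Omega\times B_{v_*}$ and $\gamma_*=\frac s{1+s}$. The notion of solution is recalled in Section 2.

**Theorem 1.1.** *Let $K$ satisfy (1.1), let $\Omega$ satisfy (1.3), and let $f$ solve (1.2). Then*
$$|f(z)-f(z')|\le C\,d(z,z')^\gamma\big(\|f\|_{L^\infty}+\|F\|_{L^\infty}\big)\qquad\text{for }z,z'\in\mathcal D,\tag{1.4}$$
*with $C=C(n,s,\lambda,\Lambda,M_0,v_*)$, where*

1. *$\gamma=\frac{s}{1+s}$ if $K$ is homogeneous;*
2. *$\gamma=\frac s2$ if $\psi$ is nondecreasing along rays;*
3. *$\gamma=\gamma_0(n,s,\lambda,\Lambda)>0$ in general.*

*In a half-space, no kernel admits an exponent larger than $\frac s{1+s}$, and no exponent larger than $\frac s2$ works for all kernels in case 2. Moreover, suppose that $K(\rho h)=\rho^{-n-2s}K(h)$ for some $\rho>1$, but $K$ is not homogeneous. Then (1.4) with $\gamma=\frac s{1+s}$ fails in some half-space.*

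Thus the universality found in [RW24] breaks down for kinetic equations, and homogeneous kernels give the best possible exponent. As $s\to1$, the exponents in cases 1 and 2 tend to the known value $\frac12$.

For $s<\frac12$ the convexity assumption cannot be dropped (Remark 6.3). We do not treat nonconvex domains for $s=\frac12$, nor kernels depending on $(t,x,v)$.

### 1.1. The optimal modulus of a given kernel

Let $\psi$ be the symbol of a symmetric Lévy process on $\mathbb R$, and assume $\psi>0$ away from the origin. Put
$$\Psi(\eta)=\int_0^\eta\psi,\qquad\sigma(\eta)=\frac{\eta\,\psi(\eta)}{\Psi(\eta)}.$$
We show in Lemma 3.2 that there is a unique homeomorphism $\Phi$ of $\mathbb C$, locally quasiconformal away from $0$, with $\Phi(0)=0$, $\Phi(-i)=-i$, and
$$\partial_{\bar\zeta}\Phi=\mathbf 1_{\{\operatorname{Im}\zeta>0\}}\,\frac{\sigma(|\zeta|)-1}{\sigma(|\zeta|)+1}\,\frac\zeta{\bar\zeta}\,\partial_\zeta\Phi.\tag{1.5}$$
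Geometrically, $\Phi$ welds two half-planes conformally, gluing the boundary point $\eta$ of one to the point $\Psi(\eta)$ of the other. We define the positive functions
$$W(a)=i\,\Phi(-ia),\qquad\beta(r)=\frac1{W'(1/r)}\qquad(a,r>0).$$
For a kernel (1.1) and $e\in\mathbb S^{n-1}$, let $\beta_e$ be the function $\beta$ of the symbol $\eta\mapsto\psi(\eta e)$.

**Theorem 1.2.** *In the setting of Theorem 1.1, assume $\|f\|_{L^\infty}+\|F\|_{L^\infty}\le1$.*

1. *If $z\in\mathcal D$ and $z_0=(t_0,x_0,v_0)\in\mathbb R\times\Sigma$, then $|f(z)|\le C\beta_{e(x_0)}\big(d(z,z_0)\big)$.*
2. *If $\beta_e(r)\le C_0r^\gamma$ for all $r\le1$ and all inner normals $e$, then (1.4) holds, with $C$ depending also on $C_0$ and $\gamma$.*

*Conversely, in $\Omega=\{x\cdot e>0\}$, the solution with $F=1$ and zero initial datum satisfies*
$$f(t,x,v)\ge c\,\beta_e(r)\quad\text{if }\ t\ge1,\quad v\cdot e\le0,\quad r:=\max\{(x\cdot e)^{\frac1{1+2s}},|v\cdot e|\}\le1.$$

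### 1.2. The half-line problem

Let $N$ be a real symmetric Lévy process with symbol $\psi$, and let
$$V_t=v+N_t,\qquad X_t=x+\int_0^tV_u\,du,\qquad\tau=\inf\{t>0:X_t\le0\}.\tag{1.6}$$
Finding the law of $V_\tau$ amounts to computing the outflow from the inflow for $v\partial_xf+Lf=0$ in $\{x>0\}$. The following formula is the heart of the paper. It does not require (1.1).

**Theorem 1.3.** *Let $N$ be any symmetric Lévy process with $\psi>0$ on $\mathbb R\setminus\{0\}$. Then, for $a,b>0$ with $a\ne b$,*
$$A(a,b):=\int_0^\infty v\,e^{-av}\,\mathbb E_{(0,v)}\big[e^{-b|V_\tau|}\big]\,dv=\frac1{(a-b)^2}-\frac{W'(a)W'(b)}{\big(W(a)-W(b)\big)^2}.\tag{1.7}$$

For $\psi=|\eta|^\alpha$ one has $W(a)=a^{2(1+\alpha)/(2+\alpha)}$. The exit law in this case was found by McKean [McK63] for $\alpha=2$, and by Profeta and Simon [PS15] for $\alpha<2$. The latter also treat nonsymmetric stable processes, and their computation relies on self-similarity.

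The decay of $\mathbb P(\tau>t)$ is the persistence problem for integrated processes; see [Sin92, DDG13] and the survey [AS15]. We solve it up to constants for all kernels (1.1).

**Theorem 1.4.** *Let $n=1$ and let $K$ satisfy (1.1). Let $x>0$, or $x=0<v$, and put $r=\max\{x^{\frac1{1+2s}},|v|\}$. Then*
$$\mathbb P_{(x,v)}(\tau>R^{2s})\le C\,\frac{\beta(r)}{\beta(R)}\qquad\text{for all }R>0.$$
*If $v\ge0$ and $R\ge r$, the reverse inequality holds with a constant $c>0$. The constants depend only on $s,\lambda,\Lambda$.*

### 1.3. Strategy of the proof

Let $\eta$ be the Fourier variable of $v$. That particles leave with negative velocity means that a certain function of $\eta$ is analytic in a half-plane. That they live in $\{x>0\}$ means that the same function is analytic in the opposite half-plane of the variable $\Psi(\eta)$. After welding the two half-planes we obtain a rational function, and (1.7) follows.

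The growth of $W$ is then a question about conformal moduli, which we answer by the length–area method. Finally, we pass to domains using one-dimensional estimates only.

Reducing a boundary value problem with a shift by conformal gluing is a classical idea [Lit00], and it is used for random walks in the quarter plane [FIM99]. Up to sign, the right-hand side of (1.7) is the Grunsky kernel of $\Phi$; see [NS95] for the related $H^{1/2}$ theory of welding. What is new, to our knowledge, is that kinetic half-space problems have this structure.

### 1.4. Organization of the paper

Section 2 collects preliminaries. We prove Theorem 1.3 in Section 3 and estimate $\beta$ in Section 4. Section 5 contains the proof of Theorem 1.4, and Section 6 those of Theorems 1.1 and 1.2.

## 2. Preliminaries

### 2.1. Characteristics and solutions

Let $N$ be the Lévy process in $\mathbb R^n$ with generator $-L$. Write $I_u=\int_0^uN$ and $N^*_u=\sup_{[0,u]}|N|$. The backward characteristic from $z=(t,x,v)$ is
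$$Z_u=(t-u,X_u,V_u),\qquad X_u=x-uv-I_u,\qquad V_u=v+N_u.$$
Let $\tau$ be the first exit time of $X$ from $\Omega$. Since $X$ reaches $\partial\Omega$ from inside, $(X_\tau,V_{\tau-})\in\Sigma$.

For bounded Borel data $f_0$ and $F$, the solution of (1.2) with initial datum $f_0$ is
$$f(z)=\mathbb E\big[f_0(X_t,V_t);\tau>t\big]+\mathbb E\int_0^{t\wedge\tau}F(Z_u)\,du.$$
By the strong Markov property, for every stopping time $\theta<t$,
$$f(z)=\mathbb E\big[f(Z_\theta);\theta<\tau\big]+\mathbb E\int_0^{\theta\wedge\tau}F(Z_u)\,du.\tag{2.1}$$

We only use (2.1). It also holds for every bounded continuous distributional solution that tends to $0$ at $\Sigma$. To see this, mollify by averaging the translates $f(t+t',x+x'+tv',v+v')$, apply Dynkin's formula in subdomains, and pass to the limit using that $(X_u,V_u)$ has a density.

For $|e|=1$, the process $N\cdot e$ has symbol $\psi(\eta e)$. Integrating $K$ over hyperplanes shows that its kernel satisfies (1.1) in dimension one, with constants depending only on $n,s,\lambda,\Lambda$.

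The function $d$ is symmetric and satisfies the triangle inequality, both up to a constant factor depending on $s$.

### 2.2. Two lemmas on the Lévy process

**Lemma 2.1.** *Let $0\le p<\min\{1,2s\}$ and $\rho>0$, and let $\theta$ be a bounded stopping time. Then*
$$\mathbb E\big[|N_\theta|^p;|N_\theta|\ge\rho\big]\le C\rho^{p-2s}\,\mathbb E\theta,\qquad\mathbb E(N_u^*)^p\le Cu^{p/2s}.\tag{2.2}$$
*Moreover, for $u=\ell^{2s}$, the law of $(I_u,N_u)$ differs from its translate by $(y,w)$ by at most $C(|y|\ell^{-1-2s}+|w|\ell^{-1})$ in total variation.*

*Proof.* Take a smooth $\vartheta\ge0$ with $\vartheta(0)=0$ and $\vartheta(y)=|y|^p$ for $|y|\ge1$. Then $|L[\vartheta(\cdot/\rho)]|\le C\rho^{-2s}$, and Dynkin's formula gives the first bound. With $p=0$ it yields $\mathbb P(N_u^*>\rho)\le Cu\rho^{-2s}$, and hence the second bound.

For the last claim, rescale to $\ell=1$. Split off from $N$ an independent process $N'$ with Lévy measure $\lambda|h|^{-n-2s}\mathbf 1_{B_1}dh$, and call its symbol $\psi_1$. The characteristic function of $(\int_0^1N',N_1')$ is $\exp(-\int_0^1\psi_1(u\xi_1+\xi_2)\,du)$, which is a Schwartz function. So this pair has a density with integrable gradient. $\square$

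**Lemma 2.2.** *Let $n=1$ and $\rho>0$. Each of the following events has probability at least $c(s,\lambda,\Lambda)>0$.*

- (a) $N^*_{\rho^{2s}}\le\rho$.
- (b) *Given $m\in\{2\rho,-4\rho\}$, there is $t_1\le\rho^{2s}/4$ such that $|N|\le\rho/4$ on $[0,t_1)$ and $|N-m|\le\rho/4$ on $[t_1,4\rho^{2s}]$.*
- (c) *$\rho/2\le|V_\tau|\le6\rho$ for the process (1.6), provided $\max\{x^{\frac1{1+2s}},|v|\}=\rho$ and either $x>0$ or $x=0<v$.*

*Proof.* Split the jumps at size $\delta\rho$. The small jumps form a martingale with variance at most $C\delta^{2-2s}\rho^2$ at time $4\rho^{2s}$. For small $\delta$, it stays in $[-\rho/8,\rho/8]$ up to that time with probability at least $\frac12$.

The large jumps in $[0,4\rho^{2s}]$ form an independent Poisson process of bounded total intensity. With probability at least $c$ there is none. With probability at least $c$ there is exactly one, which occurs before $\rho^{2s}/4$ and lies within $\rho/8$ of $m$. This proves (a) and (b).

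For (c), use (b) with $m=-4\rho$. An exit before $t_1$ is possible only if $v=-\rho$, and then its speed lies in $[\frac34\rho,\frac54\rho]$. After $t_1$ we have $V\in[-6\rho,-2\rho]$, while $X_{t_1}\le2\rho^{1+2s}$. So the exit occurs before time $4\rho^{2s}$, with speed in $[2\rho,6\rho]$. $\square$

## 3. Conformal welding and the half-line problem

In this section we prove Theorem 1.3. Here $\psi$ is any symbol as in that theorem, and $-L$ is the generator of $N$. By the Lévy–Khintchine formula,
$$\psi(\eta)=\kappa\eta^2+\int(1-\cos\eta h)\,\nu(dh),\qquad\frac{\Psi(\eta)}\eta=\frac{\kappa\eta^2}3+\int\Big(1-\frac{\sin\eta h}{\eta h}\Big)\nu(dh).$$
Using the elementary inequality $3\sin y/y\le2+\cos y$ for the first bound, we get
$$0<\sigma\le3,\qquad c\min\{1,\eta^2\}\le\Psi(\eta)/\eta\le C\max\{1,\eta^2\}.\tag{3.1}$$

### 3.1. The welding map

Let $\mathbb H^\pm=\{\pm\operatorname{Im}\zeta>0\}$ and $\tilde\Psi(\zeta)=\Psi(|\zeta|)\,\zeta/|\zeta|$. The map $\tilde\Psi$ equals $\Psi$ on $\mathbb R$ and solves (1.5) in $\mathbb H^+$.

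The coefficient in (1.5) is locally bounded away from $1$ in modulus on $\mathbb C^*=\mathbb C\setminus\{0\}$. By the measurable Riemann mapping theorem [AIM09, Chapter 5], it defines a conformal structure on $\mathbb C^*$. In this structure, $\zeta$ is a conformal coordinate on $\mathbb H^-$ and $\tilde\Psi(\zeta)$ is one on $\mathbb H^+$.

Let $m(a,b)$ be the modulus of $\{a<|\zeta|<b\}$ in this structure. We normalize it so that a Euclidean ring $\{1<|w|<R\}$ has modulus $\log R$.

**Lemma 3.1.** *With $T_1=\log(b/a)$ and $T_2=\log(\Psi(b)/\Psi(a))$,*
$$\int_a^b\frac{2\sigma}{1+\sigma}\,\frac{d\eta}\eta\le m(a,b)\le\frac{2T_1T_2}{T_1+T_2}.$$

*Proof.* The number $2\pi/m(a,b)$ is the least Dirichlet energy of a function equal to $0$ and $1$ on the two boundary circles. Compute this energy in the coordinates $\zeta$ and $\tilde\Psi(\zeta)$. By Cauchy–Schwarz along radii, the two half-rings contribute at least $\pi/T_1$ and $\pi/T_2$. This gives the upper bound.

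A function $U(\log|\zeta|)$ has energy $\pi\int U'(t)^2\big(1+1/\sigma(e^t)\big)dt$. Choosing $U'$ proportional to $\sigma/(1+\sigma)$ gives the lower bound. $\square$

**Lemma 3.2.** *The map $\Phi$ exists and is unique. The function $W$ is a real analytic bijection of $(0,\infty)$, with $W'>0$ and $W(1)=1$.*

*Proof.* By Lemma 3.1 and (3.1), $m(a,b)\ge T_2/2$. This tends to infinity as $a\to0$ or $b\to\infty$. So our doubly connected surface is conformally equivalent to $\mathbb C^*$. An equivalence preserving the two ends is unique up to a constant factor, and the normalization $\Phi(-i)=-i$ determines it.

Since $-\overline{\Phi(-\bar\zeta)}$ has the same properties, it equals $\Phi$. Hence $\Phi$ preserves the negative imaginary axis. The remaining claims hold because $\Phi$ is conformal in $\mathbb H^-$. $\square$

### 3.2. Proof of Theorem 1.3

Fix $a>0$ and let $p(v)=ve^{-av}\mathbf 1_{\{v>0\}}$. For finite measures write $\hat q(\eta)=\int e^{i\eta v}q(dv)$, so that $\hat p(\eta)=(a-i\eta)^{-2}$.

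*Step 1: the exit law.* Put $\bar N_t=t^{-1}\int_0^tN$. Starting from $(0,v)$ we have $X_t=t(v+\bar N_t)$, and
$$\mathbb Ee^{i\eta\bar N_t}=e^{-t\Psi(\eta)/\eta}.$$
Hence $\mathbb P(\bar N_t<-M)\to\frac12$ as $t\to\infty$, for every $M$. By Kolmogorov's zero-one law, $\liminf\bar N_t=-\infty$ almost surely. So $\tau<\infty$ almost surely.

Let $q=\int p(v)\,\mathbb P_{(0,v)}(V_\tau\in\cdot)\,dv$. We claim that $q$ is carried by $(-\infty,0)$ and that
$$\int|v|^{-1}q(dv)<\infty.\tag{3.2}$$

Fix a path of $N$. The function $g(t)=-\bar N_t$ is locally Lipschitz on $(0,\infty)$, and $g(\tau)=v$. For almost every $v$, the time $\tau$ is not a jump time and $g'(\tau)\ne0$. For such $v$ we have $V_\tau=-\tau g'(\tau)<0$. The area formula then gives
$$\int\frac{p(v)}{|V_\tau|}\,dv\le\int_0^\infty p(g(t))\,\frac{dt}t.$$
Since $\int\hat p=2\pi p(0)=0$, Fourier inversion gives
$$\mathbb E\,p(g(t))=\frac1{2\pi}\int\hat p(\eta)\big(e^{-t\Psi(\eta)/\eta}-e^{-t}\big)d\eta.$$
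Integrating against $dt/t$, we bound the left side of (3.2) by $\int|\hat p(\eta)|\,|\log(\Psi(\eta)/\eta)|\,d\eta$. This is finite by (3.1).

*Step 2: analyticity in $\eta$.* Define
$$D(\eta)=\int e^{i\eta v}\,\frac{q(dv)}{iv}+\frac i{a-i\eta},\qquad\operatorname{Im}\eta\le0.$$
By Step 1, $D$ is meromorphic in $\mathbb H^-$ with one simple pole, at $-ia$. Outside any neighborhood of the pole it is bounded and Lipschitz up to $\mathbb R$. Its derivative is $D'=\hat q-\hat p$.

*Step 3: analyticity in $\Psi(\eta)$.* For $\varphi\in C_c^\infty(0,\infty)$ and $x\ge0$, let
$$H(x,v)=\int_{\mathbb R}e^{i\eta v}\int_0^\infty\varphi(k)\,e^{-x/k+ik\Psi(\eta)}\,dk\,d\eta.$$
The inner integral and its $x$-derivative decay faster than any power of $\Psi(\eta)$, uniformly in $x\ge0$. By (3.1), $H$ is therefore bounded, as are $\partial_xH$ and all derivatives in $v$.

Integrating by parts in $\eta$, multiplication by $v$ becomes $i\partial_\eta$ acting on the inner integral. Since $i\partial_\eta(-k^{-1}e^{ik\Psi})=\psi\,e^{ik\Psi}$, we obtain
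$$v\,\partial_xH=LH.$$

Thus $H(X_{t\wedge\tau},V_{t\wedge\tau})$ is a bounded martingale, and $\mathbb E_{(0,v)}H(0,V_\tau)=H(0,v)$. Integrating against $p$ gives
$$\int D'(\eta)\,\hat\varphi(\Psi(\eta))\,d\eta=0.$$
After an integration by parts and a change of variables, this reads
$$\int D(\Psi^{-1}(\xi))\,\hat\varphi'(\xi)\,d\xi=0\qquad\text{for all }\varphi\in C_c^\infty(0,\infty).$$
So the bounded continuous function $D\circ\Psi^{-1}$ has spectrum in $[0,\infty)$. Its Poisson integral $\tilde D$ is therefore bounded and holomorphic in $\mathbb H^+$, and continuous up to $\mathbb R$.

*Step 4: welding.* Set $G=D$ in $\overline{\mathbb H^-}$ and $G=\tilde D\circ\tilde\Psi$ in $\mathbb H^+$. Then $G$ is continuous across $\mathbb R$.

Since $D\circ\Psi^{-1}$ is locally Lipschitz on $\mathbb R\setminus\{0\}$, the gradient of $\tilde D$ grows at most logarithmically near that set. Hence $G\in W^{1,2}_{\rm loc}(\mathbb C^*\setminus\{-ia\})$, and it solves (1.5).

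By Stoilow's factorization theorem [AIM09, Section 5.5], a continuous $W^{1,2}_{\rm loc}$ solution of (1.5) is a holomorphic function of $\Phi$. Here this function is bounded near $0$ and $\infty$, and its only other singularity is a simple pole at $\Phi(-ia)$. It is therefore a Möbius transformation.

Evaluating at $\eta=-ib$ and matching residues, we get, for some constant $c_0$,
$$\int e^{-b|v|}\,\frac{q(dv)}{|v|}+\frac1{a-b}=c_0+\frac{W'(a)}{W(a)-W(b)}.$$
Differentiating in $b$ yields (1.7). $\square$

## 4. The size of the modulus

The following proposition accounts for the exponents in Theorem 1.1.

**Proposition 4.1.** *Let $n=1$ and let $K$ satisfy (1.1). Then $\frac15\le\beta(1)\le1$, and there are $c,\gamma_0>0$, depending only on $s,\lambda,\Lambda$, such that*
$$c\,(r/R)^{\gamma_*}\le\beta(r)/\beta(R)\le(r/R)^{\gamma_0}\qquad\text{for }0<r\le R.\tag{4.1}$$
*Moreover:*

1. *If $K$ is homogeneous, then $\beta(r)\asymp r^{\gamma_*}$.*
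2. *If $\psi$ is nondecreasing on $(0,\infty)$, then $\beta(r)\le Cr^{s/2}$ for $r\le1$.*
3. *If $\psi(\rho\eta)=\rho^{2s}\psi(\eta)$ for some $\rho>1$, then $\beta(r)\asymp r^\gamma$ for some $\gamma$. We have $\gamma<\gamma_*$ unless $\psi$ is homogeneous.*
4. *For $\psi(\eta)=\sum_{j\in\mathbb Z}\rho^{-2sj}\big(1-e^{-\rho^{2j}\eta^2}\big)$ with $\rho\ge2$, this exponent satisfies $\gamma\le\frac s2+\frac{C(s)}{\log\rho}$.*

*Proof. Step 1: an ODE for $W'$.* Letting $b\to a$ in (1.7), we see that $-6A(a,a)$ is the Schwarzian derivative of $W$. Equivalently, $y=(W')^{-1/2}$ solves
$$y''=3A(a,a)\,y.$$
Clearly $A(a,a)\le a^{-2}$. Lemma 2.2(c), applied for $v\in[1/a,2/a]$, gives $A(a,a)\ge ca^{-2}$.

The function $y$ is convex and $\int^\infty y^{-2}=\infty$, so $y$ is nonincreasing. For $k>0$, the function $\omega=a^{-k}y'+ka^{-k-1}y$ therefore tends to $0$ at infinity. It satisfies
$$\omega'=a^{-k}\big(3A(a,a)-k(k+1)a^{-2}\big)y.$$
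Thus $\omega\ge0$ for $k=2$, and $\omega\le0$ for some small $k=:\gamma_0/2$. This means that $\gamma_0\le aW''/W'\le4$. The upper bound in (4.1) follows, and so does
$$W(a)\le aW'(a)\le5W(a).\tag{4.2}$$

*Step 2: moduli.* By (1.1), $\sigma$ is bounded below, so $\Phi$ is quasiconformal in $\mathbb C$. Quasiconformal maps of the plane are quasisymmetric [AIM09, Chapter 3], whence $|\Phi(\zeta)|\asymp W(|\zeta|)$. It follows that
$$m(a,b)=\log\frac{W(b)}{W(a)}+O(1),\tag{4.3}$$
with an error depending only on $\inf\sigma$.

Also $T_2=\int_a^b\sigma\,d\eta/\eta=(1+2s)T_1+O(1)$. Lemma 3.1 and (4.2) now give
$$\int_a^b\frac{\sigma-1}{\sigma+1}\,\frac{d\eta}\eta-C\le\log\frac{W'(b)}{W'(a)}\le\gamma_*\log\frac ba+C.$$
This completes the proof of (4.1).

In case 1 we have $\sigma=1+2s$, and the two bounds agree. In case 2 we have $1\le\sigma\le3$, so $\frac{\sigma-1}{\sigma+1}\ge\frac{\sigma-1}4$. The left-hand side is then at least $\frac s2T_1-C$.

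*Step 3: log-periodic symbols.* In case 3, uniqueness gives $\Phi(\rho\zeta)=\rho^{1+\gamma}\Phi(\zeta)$, where $\rho^{1+\gamma}=W(\rho)$. Hence $\beta(r)\asymp r^\gamma$.

Put $T=\log\rho$. The set $\Phi(\{1<|\zeta|<\rho\})$ is a fundamental domain for multiplication by $\rho^{1+\gamma}$. So $\log|w|$ has Dirichlet energy $2\pi(1+\gamma)T$ on it. On the other hand, $\log|\Phi|$ increases by $(1+\gamma)T$ along each radius. Arguing as in Lemma 3.1,
$$2\pi(1+\gamma)T\ge\pi(1+\gamma)^2T^2\Big(\frac1T+\frac1{(1+2s)T}\Big).$$
This says that $\gamma\le\gamma_*$. Equality forces $\log|\Phi|$ to be affine in $\log|\zeta|$ on $\mathbb H^-$, and affine in $\log\Psi(|\zeta|)$ on $\mathbb H^+$. Comparing the two on the positive axis shows that $\Psi$ is homogeneous.

*Step 4: the example.* In case 4, the kernel is a sum of Gaussians and satisfies (1.1) with constants depending on $\rho$. The symbol is increasing, so $1\le\sigma\le3$. On $[1,\rho]$ we have $\psi\asymp1+\rho^{2s-2}\eta^2$, with constants depending only on $s$.

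Apply (4.3) and the upper bound of Lemma 3.1 on two intervals. On $[1,\rho^{1-s}]$ we have $T_2=T_1+O(1)$, and on $[\rho^{1-s},\rho]$ we have $T_2=3T_1+O(1)$. We get
$$\log W(\rho)\le(1-s)T+\tfrac32sT+C(s),$$
which is the claim. $\square$

## 5. Survival probabilities

In this section we prove Theorem 1.4. We use (4.1) freely, together with the fact that $\tau$ is nondecreasing in both $x$ and $v$. Let $\mathbb P^r$ be the law of the process (1.6) with $x=0$ and with $V_0$ distributed according to $r^{-2}ve^{-v/r}dv$ on $(0,\infty)$.

*Proof of Theorem 1.4. Step 1: the exit speed.* Put $a=1/r$ and $b=1/R$. By (1.7),
$$h(r,R):=\mathbb E^r\big[1-e^{-|V_\tau|/R}\big]=1-\frac{a^2}{(a-b)^2}+\frac{a^2W'(a)W'(b)}{(W(a)-W(b))^2}.$$
For $R\ge2r$ we have $W(a)-W(b)\asymp aW'(a)$. So the last term is comparable to $\beta(r)/\beta(R)$. The first two terms add up to a number in $[-Cr/R,0]$. Since $\gamma_*<1$, we conclude that
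$$h(r,R)\le C\frac{\beta(r)}{\beta(R)}\quad\text{for all }r,R,\qquad h(r,R)\ge c\frac{\beta(r)}{\beta(R)}\quad\text{for }R\ge C_1r.\tag{5.1}$$

*Step 2: the upper bound.* Let $T=R^{2s}$, and let $J$ be the time of the first jump of size larger than $2R$. Such jumps occur at a rate $\nu_R\ge c/T$. By the compensation formula,
$$\mathbb P^r(J\le\tau)\ge\nu_R\,\mathbb E^r(\tau\wedge T\wedge J)\ge c\,\mathbb P^r(\tau>T,\ J>T).$$
Hence $\mathbb P^r(\tau>T)\le C\,\mathbb P^r(J\le\tau)$.

On $\{J\le\tau\}$, the speed $|V|$ reaches $R$ no later than $\tau$. Applying Lemma 2.2(c) at the first such time gives $\mathbb P^r(J\le\tau)\le Ch(r,R)$. Therefore
$$\mathbb P^r(\tau>R^{2s})\le C\beta(r)/\beta(R).\tag{5.2}$$

By monotonicity in $v$, the same bound holds under $\mathbb P_{(0,4r)}$. By Lemma 2.2(a), with probability at least $c$ the process started at $(0,4r)$ survives until time $r^{2s}$, and then has $X\ge r^{1+2s}$ and $V\ge r$. Monotonicity and the Markov property give the upper bound of the theorem.

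*Step 3: the lower bound.* For $\varepsilon\in(0,1)$ and $y\ge0$ we have
$$1-e^{-y}\le2\varepsilon(1-e^{-y/\varepsilon})+\mathbf 1_{\{y>\varepsilon\}}.$$
So $h(r,R)\le2\varepsilon h(r,\varepsilon R)+\mathbb P^r(|V_\tau|>\varepsilon R)$. The first term is at most $C\varepsilon^{1-\gamma_*}\beta(r)/\beta(R)$. Fixing $\varepsilon$ small and using (5.1), we find
$$\mathbb P^r(|V_\tau|>\rho)\ge c_1\beta(r)/\beta(\rho)\qquad\text{for }\rho\ge C_2r.$$

Let $T=(\delta\rho)^{2s}$ with $\delta\in(0,1)$, and let $M>1$. The probability on the left is at most
$$\mathbb P^r\big(|N_{\tau\wedge T}|\ge\tfrac\rho2\big)+\mathbb P^r(\tau>T,\,V_0>Mr)+\mathbb P^r\big(V_0>\tfrac\rho2\big)+\mathbb P_{(0,Mr)}(\tau>T).$$
We bound the first three terms by multiples of $\beta(r)/\beta(\rho)$.

- By (2.2) and (5.2), the first is at most $C\rho^{-2s}\mathbb E^r(\tau\wedge T)\le C\delta^{2s-\gamma_*}\beta(r)/\beta(\rho)$.
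- By Step 2, the second is at most $C\delta^{-\gamma_*}\big(\int_M^\infty y^{1+\gamma_*}e^{-y}dy\big)\beta(r)/\beta(\rho)$.
- The third is at most $4r/\rho\le C(r/\rho)^{1-\gamma_*}\beta(r)/\beta(\rho)$.

Choose $\delta$ small, then $M$ large, then $\rho/r$ large. We obtain
$$\mathbb P_{(0,Mr)}\big(\tau>(\delta\rho)^{2s}\big)\ge\tfrac{c_1}2\,\beta(r)/\beta(\rho).$$
After renaming the parameters, this is the lower bound for the starting point $(0,r)$ when $R/r$ is large. Monotonicity in $R$ extends it to all $R\ge r$.

Finally, consider a general $(x,v)$ with $v\ge0$. If $v=r$, use monotonicity in $x$. If $x=r^{1+2s}$, Lemma 2.2(b) with $m=2r$ shows that the process reaches $\{V\ge r\}$ before $\tau$ with probability at least $c$. This reduces the claim to the previous case. $\square$

## 6. Boundary regularity

We now prove Theorems 1.1 and 1.2. We first establish the decay at $\Sigma$ and then deduce the Hölder estimate.

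### 6.1. Decay at the incoming boundary

Seen from a particle with bounded velocity, a curved boundary recedes at most quadratically in time. The next lemma shows that this is harmless when $s>\frac12$.

**Lemma 6.1.** *In the setting of Theorem 1.4, let $x>0$ and $M\ge0$, with $M=0$ if $s\le\frac12$. There are $T_0\in(0,\frac14]$ and $C$, depending only on $s,\lambda,\Lambda,M$, such that*
$$\mathbb P_{(x,v)}\big(X_t>-Mt^2\text{ for all }t\le R^{2s}\big)\le C\beta(r)/\beta(R)\qquad\text{whenever }R^{2s}<T_0.$$

*Proof.* For $M=0$ this is Theorem 1.4, so let $M>0$ and $s>\frac12$. Put
$$\theta=T_0\wedge\inf\{t:X_t\le-Mt^2\},\qquad Q=\sup_{R^{2s}<T_0}\beta(R)\,\mathbb P(\theta>R^{2s})<\infty.$$
For $j\ge0$ let $t_j=2^{-j}T_0$, $\delta_j=Mt_j^2$ and $\tau_j=\inf\{t:X_t\le-\delta_j\}$. These times are predictable, so almost surely $V$ does not jump at $\tau_j$, and $V_{\tau_j}\le0$.

Let $\mathbf e$ be an independent exponential time with mean $R^{2s}$. Integrating the upper bound of Theorem 1.4, and using $\gamma_*<2s$, shows that it remains valid with $\mathbf e$ in place of $R^{2s}$.

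On $\{\theta>\mathbf e\}$ we have $\tau_0>\mathbf e$. So there are two possibilities.

- We have $X\ge0$ on $[0,\mathbf e]$. Then the path started from $(2x,v)$ survives until $\mathbf e$.
- We have $\tau_j\le\mathbf e<\tau_{j-1}$ for some $j\ge1$. Then $-\delta_j=X_{\tau_j}>-M\tau_j^2$, so $t_j<\tau_j<\theta$.

By the strong Markov property at $\tau_j$, the lack of memory of $\mathbf e$, and monotonicity,
$$\mathbb P(\theta>\mathbf e)\le\mathbb P_{(2x,v)}(\tau>\mathbf e)+\sum_{j\ge1}\mathbb P(\theta>t_j)\,\mathbb P_{(\delta_{j-1},0)}(\tau>\mathbf e).$$
The left-hand side is at least $\frac12\mathbb P(\theta>R^{2s})$. Multiplying by $\beta(R)$ and using (4.1), we get, for small $T_0$,
$$Q\le C\beta(r)+CQ\sum_{j\ge1}\frac{\beta\big(\delta_{j-1}^{1/(1+2s)}\big)}{\beta\big(t_j^{1/2s}\big)}\le C\beta(r)+CQ\sum_{j\ge1}\Big(4Mt_j^{1-\frac1{2s}}\Big)^{\frac{\gamma_0}{1+2s}}.$$
Since $s>\frac12$, the last term is at most $Q/2$ when $T_0$ is small. $\square$

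**Proposition 6.2.** *Part 1 of Theorem 1.2 holds for all $z\in[\frac12,2)\times\Omega\times B_{v_*}$.*

*Proof.* Write $\rho=d(z,z_0)$, $e=e(x_0)$ and $\beta=\beta_e$. We may assume $\rho\le1$. Let $M=M_0(2v_*+2)^2$, and take $T_0$ from Lemma 6.1 for the constant $2M$. Put
$$J=\inf\{u:|N_u|\ge1\},\qquad\theta=\tau\wedge J\wedge T_0.$$
By (2.1) at time $J\wedge T_0$, and by (2.2),
$$|f(z)|\le\mathbb P(|N_\theta|\ge1)+\mathbb P(\theta=T_0)+\mathbb E\theta\le C\,\mathbb E\theta.$$
Since $\int_0^1du/\beta(u^{1/2s})\le C$, it suffices to prove
$$\mathbb P(\theta>R^{2s})\le C\beta(\rho)/\beta(R)\qquad\text{for }R^{2s}<T_0.\tag{6.1}$$
This is trivial for $R\le2\rho$, so let $R>2\rho$.

Put $u_0=t-t_0$, so that $|u_0|\le\rho^{2s}$. For $\rho^{2s}\le u<\theta$, write
$$X_u-x_0=(x-u_0v-x_0)-(u-u_0)v-I_u.$$
Here $|x-u_0v-x_0|\le\rho u$, $\ 0\le u-u_0\le2u$, and $|I_u|\le u$. Also $-v\cdot e\le\rho$, because $v_0\cdot e\ge0$. Hence
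$$|X_u-x_0|\le(2v_*+2)u,\qquad(X_u-x_0)\cdot e\le Y_u:=3\rho u-I_u\cdot e.$$
Since $X_u\in\Omega$, condition (1.3) gives $Y_u>-Mu^2$.

Therefore, on $\{\theta>R^{2s}\}$, the process $\tilde Y_w=Y_{\rho^{2s}+w}+2M\rho^{4s}$ satisfies $\tilde Y_w>-2Mw^2$ for $0\le w\le R^{2s}-\rho^{2s}$. This is a process of the form (1.6), driven by the increments of $-N\cdot e$. Its initial state has size $r\le C(\rho+N^*_{\rho^{2s}})$. Here we used that $M\rho^{4s}\le M\rho^{1+2s}$, as $M=0$ or $s>\frac12$.

By the Markov property, Lemma 6.1, (4.1) and (2.2),
$$\mathbb P(\theta>R^{2s})\le C\,\mathbb E\big(1+N^*_{\rho^{2s}}/\rho\big)^{\gamma_*}\,\frac{\beta(\rho)}{\beta(R)}\le C\,\frac{\beta(\rho)}{\beta(R)}.$$
This is (6.1). $\square$

### 6.2. Hölder estimates and optimality

*Proof of Theorem 1.2.* Part 1 follows from Proposition 6.2. In the half-space, $(X\cdot e,-V\cdot e)$ is a process of the form (1.6). For $F=1$, $f_0=0$ and $t\ge1$ we have $f(z)=\mathbb E(\tau\wedge t)\ge\mathbb P(\tau>1)$. So the lower bound follows from Theorem 1.4.

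It remains to prove part 2. Note that $\gamma\le\gamma_*$ by (4.1).

*Step 1: reduction.* Let $z,z'\in\mathcal D$ with $t'\le t$. Set $\varepsilon=d(z,z')$, and let $\rho$ be the minimum of $4^{-1/2s}$ and $d(z,\mathbb R\times\Sigma)$. Proposition 6.2, applied with $v_*+1$, and the bound $|f|\le1$ give
$$|f(z'')|\le C\big(\rho+d(z,z'')\big)^\gamma\qquad\text{for all }z''\in[\tfrac12,2)\times\Omega\times\mathbb R^n.\tag{6.2}$$
This proves the claim if $\varepsilon\ge c_2\rho$, for any fixed $c_2>0$.

Assume now $\varepsilon<c_2\rho$ with $c_2$ small. Define $\ell\in[\varepsilon,\rho]$, a time $t_*$, and an exponent $p$ by
$$\frac\ell\rho=\Big(\frac\varepsilon\rho\Big)^{\frac1{2+2s}},\qquad t_*=t'-\ell^{2s},\qquad p=\frac{2s}{1+2s}.$$
Then $p<\min\{1,2s\}$ and
$$(\ell/\rho)^{2s}=(\varepsilon/\ell)^p=(\varepsilon/\rho)^{\gamma_*}.\tag{6.3}$$

*Step 2: removing the boundary.* On the slice $\{t=t_*\}$, let $g=f$ at those points of $\Omega\times\mathbb R^n$ that lie within distance $\rho$ of $z$, and let $g=0$ elsewhere. By (6.2), $|g|\le C\rho^\gamma$.

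Run the characteristic from $\tilde z\in\{z,z'\}$ for the time $T\le2\ell^{2s}$ needed to reach this slice. Let $J=\inf\{u:|N_u|\ge\rho/4\}$. If $c_2$ is small, then $d(z,Z_{u-})<\rho$ for all $u\le J\wedge T$. Exits occur only through $\Sigma$, so $\tau>J\wedge T$.

We apply (2.1) at time $J\wedge T$, and then (6.2) and (2.2). This gives
$$\big|f(\tilde z)-\mathbb E\,g(Z_T)\big|\le C\,\mathbb E\big[|N_J|^\gamma;J\le T\big]+T\le C\rho^\gamma(\ell/\rho)^{2s}.$$
The expectation on the left refers to the characteristic in the whole space, with no absorption.

*Step 3: comparing the two laws.* When the characteristic from $z$ reaches time $t'$, its velocity differs from $v'$ by at most $\varepsilon+N^*_{\varepsilon^{2s}}$. Its position differs from $x'$ by at most $\varepsilon^{2s}(\varepsilon+N^*_{\varepsilon^{2s}})$. Both characteristics then run for a further time $\ell^{2s}$.

By Lemma 2.1, their laws on the slice differ in total variation by at most
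$$C\,\mathbb E\min\Big\{1,\frac{\varepsilon+N^*_{\varepsilon^{2s}}}\ell\Big\}\le C(\varepsilon/\ell)^p.$$
Together with Step 2 and (6.3), this gives
$$|f(z)-f(z')|\le C\rho^\gamma(\varepsilon/\rho)^{\gamma_*}\le C\varepsilon^\gamma.\qquad\square$$

*Proof of Theorem 1.1.* The three estimates follow from part 2 of Theorem 1.2 and Proposition 4.1, applied to the symbols $\psi(\eta e)$.

For the negative statements, take $\Omega=\{x\cdot e>0\}$, $F=1$ and $f_0=0$, and suppose that (1.4) holds. Compare $z=(1,r^{1+2s}e,0)$ with $z'=(1,\delta e,0)$ and let $\delta\to0$. By Theorem 1.2, $f(z')\to0$ and $f(z)\ge c\beta_e(r)$. Hence
$$\beta_e(r)\le Cr^\gamma\qquad\text{for }r\le1.$$
By (4.1), this forces $\gamma\le\gamma_*$.

The radial symbols $\psi(\xi)=\sum_j\rho^{-2sj}(1-e^{-\rho^{2j}|\xi|^2})$ come from kernels of type (1.1) and increase along rays. By part 4 of Proposition 4.1, they exclude any given $\gamma>\frac s2$ once $\rho$ is large.

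Finally, let $K$ be log-periodic but not homogeneous. Since $\psi$ determines $K$, the function $\eta\mapsto\psi(\eta e)$ is not homogeneous for some $e$. Part 3 of Proposition 4.1 then excludes $\gamma=\gamma_*$ in the corresponding half-space. $\square$

**Remark 6.3.** Let $s<\frac12$, $n\ge2$ and $\Omega=\{|x|>1\}$. Then $N$ has bounded variation and no drift. So $N_u=o(u)$ and $I_u=o(u^2)$ almost surely as $u\to0$ (see [Ber96]).

The characteristic from $x=(1+\delta)e_1$, $v=e_2$ satisfies $|X_u|>\sqrt{1+u^2}-|I_u|$. With probability at least $\frac12$, it therefore stays in $\Omega$ for a positive time independent of $\delta$. So the solution with $F=1$ and $f_0=0$ does not tend to zero at the grazing point $(e_1,e_2)\in\Sigma$. Thus Theorem 1.2 fails in this smooth domain.
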